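\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newenvironment{proclaim}[1]{\par\medskip\noindent{\bf #1} \it}{\par\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cU}{\mathcal U}
\newcommand{\bl}{b_1^{(2)}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[JSJ-decompositions and Bernoulli shifts]
{JSJ-decompositions of hyperbolic groups, treeings and Bernoulli shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By iterating JSJ-decompositions we produce a canonical finite family of subgroups in every hyperbolic group $G$. Every free probability measure preserving action of $G$ is treeable relative to this family, and the Bernoulli shifts of its members are cocycle superrigid with countable targets. Thus $G$ is strongly treeable if and only if the family is empty. If $G$ is one-ended and not virtually a surface group, its Bernoulli shifts are cocycle superrigid if and only if no vertex group of its JSJ-decomposition has infinitely many ends. The construction of treeings applies to slender splittings of finitely generated groups.
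\end{abstract}

\maketitle

\section{Introduction}
JSJ-decompositions were invented to locate the flexibility of a $3$-manifold. By a theorem of Johannson \cite{J}, a homotopy equivalence between Haken manifolds with incompressible boundary can be deformed to a homeomorphism outside the characteristic submanifold. Sela \cite{S} carried the decomposition over to hyperbolic groups, where it accounts for the outer automorphisms. Rips--Sela \cite{RS}, Dunwoody--Sageev \cite{DS} and Fujiwara--Papasoglu \cite{FP} extended it to finitely presented groups. The last of these papers treats all splittings over {\it slender} groups, the groups all of whose subgroups are finitely generated. Bowditch \cite{B} and Papasoglu \cite{Pa} showed that the decomposition over two-ended groups is preserved by quasi-isometries. Our aim is to show that it also locates the flexibility of measure preserving actions.

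Let $G$ act on a probability space $X$, preserving the measure. A {\it cocycle} is a measurable map $c:G\times X\to\Lambda$ into a countable group such that $c(gh,x)=c(g,hx)c(h,x)$. It is {\it cohomologous} to $c'$ if $c(g,x)=u(gx)c'(g,x)u(x)^{-1}$ for some $u:X\to\Lambda$. We call the action {\it superrigid} if every cocycle into every countable group is cohomologous to a homomorphism. At the other extreme, a free action is {\it treeable} if its orbits are the components of a measurable forest. The group is {\it strongly treeable} if all its free actions are treeable.

Popa \cite{P1,P2} discovered that the Bernoulli shifts of infinite Kazhdan groups, and of non-amenable products of two infinite groups, are superrigid. Further criteria are in \cite{PS,BT}. Characterizing the groups with this property is Problem IV in Ioana's survey \cite{I}, where the conjectured answer is the vanishing of the first $\ell^2$-Betti number $\bl$. Treeable groups were studied by Gaboriau \cite{G1,G2} and by Bridson--Tweedale--Wilton \cite{BTW}. The first one-ended non-amenable strongly treeable groups, surface groups and elementarily free groups among them, were found by Conley--Gaboriau--Marks--Tucker-Drob \cite{CGMT}.

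We determine exactly which hyperbolic groups have each of these two properties, and we show that every hyperbolic group is assembled from the two extremes.

The answer cannot be read off from the corresponding property of the vertex groups, nor from the presence of surface pieces. Consider a double $G=V*_{\langle w\rangle}V$, where $w$ is so complicated that this amalgam is the JSJ-decomposition. If $V$ is free, $G$ turns out to be strongly treeable. If $V$ is a closed surface group, then $V$ is still strongly treeable, but the Bernoulli shifts of $G$ are superrigid.

The reason is the following. A cocycle over a Bernoulli shift can be perturbed by resampling a few coordinates. If its class changes, the change is recorded by a sparse random system of walls. The walls in a rigid vertex group must cross the edge groups, and must then run along them for a long time. This can be arranged when the walls in the vertex group are finite. An entropy inequality forbids it when they are infinite.

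We need some terminology. A finitely generated group is {\it tight} if it is one-ended and has no graph of groups decomposition with slender edge groups in which a vertex group has infinitely many ends. Treeability relative to a family of subgroups (Definition \ref{def:rel}) is the measurable counterpart of a splitting over finite groups with these subgroups as the infinite vertex groups. The JSJ-decomposition of a hyperbolic group is always that of Bowditch.

Section 2 contains the facts that we use about actions and hyperbolic groups. In section 3 we construct treeings. The main step is Proposition \ref{prop:cone}, and hyperbolicity is not needed: a finitely generated group with a bound on the orders of its finite subgroups is strongly treeable relative to finitely many tight subgroups. In section 4 we study sparse random sets. The main step there is Proposition \ref{prop:gaps}, which is what allows us to treat groups that split. In section 5 we prove superrigidity, and in section 6 we combine the two halves.

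\begin{proclaim}{Theorem \ref{thm:main}.}
Every hyperbolic group $G$ has a finite almost malnormal family $\cR(G)$ of subgroups, unique up to conjugacy, such that
\begin{enumerate}
\item each member is hyperbolic, tight and not virtually a surface group;
\item $G$ is strongly treeable relative to $\cR(G)$;
\item the Bernoulli shifts of each member are superrigid;
\item every finitely generated one-ended subgroup of $G$ whose Bernoulli shifts are superrigid is conjugate into a member.
\end{enumerate}
The group $G$ is strongly treeable if and only if $\cR(G)$ is empty.
\end{proclaim}

The case $\cR(G)=\{G\}$ is visible in a single JSJ-decomposition.

\begin{proclaim}{Theorem \ref{thm:char}.}
For a one-ended hyperbolic group $G$ the following are equivalent.
\begin{enumerate}
\item Every Bernoulli shift of $G$ is superrigid.
\item Some free action of $G$ is superrigid.
\item $G$ is tight and not virtually a surface group.
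\item $G$ is not virtually a surface group, and no vertex group of its JSJ-decomposition has infinitely many ends.
\end{enumerate}
\end{proclaim}

For torsion-free $G$, the members of $\cR(G)$ can be recovered from the von Neumann algebra of a Bernoulli shift (Corollary \ref{cor:oe}).

\section{Actions and hyperbolic groups}
\subsection{Actions}
Actions on a probability space $(X,\Pr)$ preserve the measure, spaces are standard, and null sets are ignored. A {\it random} object is one that depends measurably and equivariantly on $x\in X$. The {\it density} of a random set $D\subset G$ is $\Pr(1\in D)$. {\it Mass transport} is the identity $\E\sum_gF(1,g)=\E\sum_gF(g,1)$ for random $F:G\times G\to[0,\infty]$.

Over a free action, a finite subgroup has a fundamental domain. So a choice attached to an object with finite stabilizer can be made randomly. There are also random maximal families of disjoint finite sets of any prescribed kind \cite[Lemma 7.3]{KM}.

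A {\it Bernoulli shift} is the action on $K^G$ with a product measure, where $K$ is not a single atom. Its restriction to an infinite subgroup is again a Bernoulli shift, and is free and mixing. If a finite symmetric set $S$ generates a non-amenable subgroup, the operator $\Pi f(x)=|S|^{-1}\sum_{s\in S}f(s^{-1}x)$ has norm less than $1$ on the $L^2$-functions of mean zero. In particular there is $C$ such that
\begin{equation}\label{eq:expand}
\Pr(B)\le C\sum_{s\in S}\Pr(B\triangle sB)\qquad\text{whenever }\Pr(B)\le 1/2 .
\end{equation}

\subsection{Hyperbolic groups}
Let $G$ be hyperbolic, with a fixed word metric. We write $\partial A\subset\partial G$ for the limit set of $A\subset G$. A set is {\it $r$-connected} if any two of its points are joined within it by steps of length at most $r$. Its {\it $r$-components} are defined accordingly. The boundary of a one-ended hyperbolic group is connected and has no cut point \cite{B,Sw}.

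\begin{thm}[Bowditch {\cite[sections 1, 5 and 6]{B}}]\label{thm:bow}
Let $G$ be one-ended, hyperbolic and not virtually a surface group. Then $G$ acts minimally and cocompactly on a canonical tree, possibly a point, with two-ended edge stabilizers and quasiconvex vertex stabilizers. A vertex stabilizer is two-ended, or hanging Fuchsian, or non-elementary and rigid. Adjacent vertices have different types, and hanging Fuchsian groups have infinitely many ends. If $V$ is the stabilizer of a rigid vertex $v$, then:
\begin{enumerate}
\item no set of at most two points of $\partial G$ separates two points of $\partial V$;
\item $\partial G$ is the union of $\partial V$ and of closed sets $\partial_e$, one for each edge $e$ at $v$, whose diameters tend to zero. The set $\partial_e$ contains $\partial G_{v'}$ for each vertex $v'$ beyond $e$. It meets $\partial V$ in $\partial G_e$, and meets the other sets $\partial_{e'}$ only in points of $\partial V$.
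\end{enumerate}
\end{thm}

A point $x\in G$ is an {\it $r$-center} of $(a,b,c)$ if the Gromov products $(a|b)_x$, $(b|c)_x$, $(a|c)_x$ are at most $r$. Let $\nu$ be a measure on $G$ of finite total mass $|\nu|$. We call $x$ {\it $(r,K)$-heavy} if there are sets $A_1,A_2,A_3$ of measure at least $K$ such that $x$ is an $r$-center of every triple in $A_1\times A_2\times A_3$. The next lemma is a version of a lemma of Benjamini--Schramm \cite{BS}; see also \cite{H}.

\begin{lem}[Heavy points]\label{lem:heavy}
There are at most $C_r|\nu|/K$ points which are $(r,K)$-heavy, where $C_r$ depends only on $G$ and $r$.
\end{lem}

\begin{proof}
Implied constants depend on $G$ and $r$. We first show that the triples of a finite set $Z$ have $O(|Z|)$ $r$-centers in all. Fix $z\in Z$ and a geodesic spanning tree of the Cayley graph rooted at $z$. The {\it level} of a point is its distance from $z$. Let $B$ consist of $Z$ and the branch points of the subtree spanned by $Z$. Then $|B|\le2|Z|$, and $B$ cuts this subtree into at most $2|Z|$ arcs, which we orient away from $z$.

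Let $x$ be an $r$-center of $(a,b,c)\in Z^3$. By hyperbolicity it is an $O(1)$-center of $z$ and two of these points, say $a$ and $b$. So the paths from $z$ to $a$ and to $b$ pass within $O(1)$ of $x$, at level $(a|b)_z+O(1)$. Discarding $O(|Z|)$ points, we may assume that $x$ is far from $B$. Near $x$ the two paths then run in arcs $\sigma,\sigma'$ which extend far below and far above this level. The terminal points of $\sigma,\sigma'$ have Gromov product $(a|b)_z+O(1)$ at $z$, so the pair $(\sigma,\sigma')$ determines $x$ up to $O(1)$. Below $x$ the two paths fellow travel, so the initial point of one of the arcs is within $O(1)$ of the other arc. There are $O(|Z|)$ such pairs of arcs.

Now put each $h\in G$ in $Z$ independently with probability $1-e^{-2\nu(h)/K}$. The expected size of $Z$ is at most $2|\nu|/K$. A heavy point is an $r$-center of a triple of $Z$ with probability at least $1-3e^{-2}>1/2$.
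\end{proof}

\section{Relative treeings}
\subsection{Definition and first properties}
\begin{defn}[Relative treeing]\label{def:rel}
Let $\cP$ be a finite family of infinite subgroups of $G$. A free action of $G$ is {\it treeable relative to $\cP$} if there is a countable $G$-graph $\Theta$ with finite edge stabilizers which has a random spanning tree, and whose vertices with infinite stabilizer form the $G$-set $\bigsqcup_{P\in\cP}G/P$. If this holds for all free actions, $G$ is {\it strongly treeable relative to $\cP$}.
\end{defn}

For $\cP=\emptyset$ this is ordinary treeability, since treeability is invariant under stable orbit equivalence \cite{G1}. In general it is a form of the free product decompositions of \cite{G2,AG}.

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item Two distinct vertices of $\Theta$ have finite common stabilizer. Thus $\cP$ is almost malnormal.
\item If $G$ is strongly treeable relative to $\cP$, and $P\in\cP$ is strongly treeable relative to $\mathcal Q$, then $G$ is strongly treeable relative to $(\cP\setminus\{P\})\cup\mathcal Q$.
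\item Finite groups, two-ended groups and virtually surface groups are strongly treeable.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take the first edge of the path between the two vertices in the random tree. Its law is invariant under the common stabilizer, which therefore has a finite orbit of edges.

(2) Replace each vertex $gP$ by the corresponding translate of the graph for $P$, with its random tree. Replace each edge of $\Theta$ by all of its possible reattachments, and choose one of them randomly.

(3) A two-ended group acts properly on a line. A virtually surface group is an extension of a discrete subgroup of ${\rm Isom}(\mathbb H^2)$ by a finite normal subgroup $F$. (Our surfaces are closed and hyperbolic.) The action of $G/F$ on $X/F$ is treeable by \cite{CGMT}, which gives a random tree on the set $G/F$.
\end{proof}

\begin{lem}[Fixed vertex]\label{lem:fix}
Let an action of $G$ on $X$ be treeable relative to $\cP$. Let a finitely generated one-ended group $H$ have a free superrigid action on $X$ of the form $hx=\omega(h,x)x$, with $\omega(h,x)\in G$. Then there is a map $\theta:X\to\bigsqcup G/P$ such that $\theta(hx)=\omega(h,x)\theta(x)$. If $H<G$ acts by restriction, then $H$ is conjugate into a member of $\cP$.
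\end{lem}

\begin{proof}
Let $v_0,v_1,\dots$ represent the orbits of vertices of $\Theta$, with stabilizers $P_i$. For each oriented edge $e$ choose a random $f(e)\in G$ such that the origin of $e$ is $f(e)v_{i(e)}$. Let $\Lambda$ be generated by the $P_i$ and by symbols $t(i,g,j)$, $g\in G$, subject to $t(i,g,j)^{-1}=t(j,g^{-1},i)$. It is a free product of the $P_i$ and of cyclic groups. Let $p:\Lambda\to G$ extend the inclusions and send $t(i,g,j)$ to $g$. Put $t(e)=t(i(e),f(e)^{-1}f(\bar e),i(\bar e))$. If $e_1,\dots,e_n$ is a path from $av_0$ to $bv_0$ in the random tree, put
\[
\lambda_x(a,b)=\big(a^{-1}f(e_1)\big)\,t(e_1)\,\big(f(\bar e_1)^{-1}f(e_2)\big)\cdots t(e_n)\,\big(f(\bar e_n)^{-1}b\big),
\]
each bracket being read in the appropriate $P_i$. Backtracking does not change this element. Hence $c(g,x)=\lambda_x(g^{-1},1)$ is a cocycle, and $pc(g,x)=g$.

By superrigidity, $c(\omega(h,x),x)$ is cohomologous to a homomorphism $\rho:H\to\Lambda$. Applying $p$ we get $q:X\to G$ with
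\[
q(hx)=\omega(h,x)\,q(x)\,p\rho(h)^{-1}.
\]
The translates of a level set of $q$ by $\ker\rho$ are disjoint, so $\ker\rho$ is finite. As $H$ is one-ended, $\rho(H)\subset\lambda P_i\lambda^{-1}$ for some $\lambda$ and some infinite $P_i$. Put $\theta(x)=q(x)p(\lambda)v_i$. In the last case of the lemma the law of $\theta$ is $H$-invariant. So $H$ has a finite orbit of vertices, which is a single vertex by Lemma \ref{lem:basic}(1).
\end{proof}

\subsection{Coning off lines}
The next proposition makes finitely many hyperbolic elements of a splitting over finite groups elliptic, by a measurable change of the tree. As in \cite{CGMT}, we obtain the tree by collapsing the cells of a $2$-complex from infinity.

\begin{prop}[Coning]\label{prop:cone}
Let $V$ act cocompactly on a tree $T$ with finite edge stabilizers. Let $\cL$ be a finite union of orbits of axes of hyperbolic elements. Form $\widehat T$ by adding a vertex for each $\ell\in\cL$ and joining it to all vertices of $\ell$. Then $\widehat T$ has a random spanning tree over every free action of $V$.
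\end{prop}

\begin{proof}
We may assume $\cL\ne\emptyset$. A {\it flag} is a pair $(\ell,e)$, where $e$ is an edge of $\ell\in\cL$. There are finitely many orbits of flags, so each edge lies on at most $k$ lines, for some $k$. Distinct lines $\ell,\ell'$ do not share a ray, since otherwise infinitely many translates of $\ell'$ along $\ell$ would contain one edge. Hence distinct lines share at most $b$ edges, for some $b$.

The quotient of $X\times\{\text{flags}\}$ by $V$ has finite measure, which we normalize to $1$. Put $L_j=(b+1)4^{kj}$. Taking successive maximal $L_j$-separated subsets, we obtain nested random partitions of the lines into {\it $j$-blocks}, $j\ge0$, of lengths between $L_j$ and $3L_j$. We regard blocks as sets of flags.

We claim that there are random unions $U_{j+1}$ of $(j+1)$-blocks, with summable measures, such that:

\smallskip
\noindent$(*)$ each $j$-block not in $U_{j+1}$, say on $\ell$, has an edge $e$ with $(\ell',e)\in U_{j+1}$ for all lines $\ell'\ne\ell$ through $e$.
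\smallskip

In each $j$-block mark $4^{kj}$ edges spaced $b+1$ apart. No other line contains two of them, so the other flags at the marked edges lie in distinct $(j+1)$-blocks. By freeness, these are distinct points of the measure space of $(j+1)$-blocks modulo $V$. Partition that space into finitely many cells, so finely that these points lie in distinct cells, except for a set of $j$-blocks of measure at most $2^{-j}$. Select each cell independently with probability $2^{-j}$. Say that a $j$-block {\it fails} if none of its marked edges has all its other flags in selected blocks. A non-exceptional block fails with probability at most
\[
(1-2^{-jk})^{4^{kj}}\le \exp(-2^{kj})\le 2^{-j}.
\]
Let $U_{j+1}$ consist of the selected $(j+1)$-blocks and of those containing a failed block. Then $(*)$ holds, and the expected measure of $U_{j+1}$ is at most $(1+6\cdot4^k)2^{-j}$. Fixing a selection that achieves this bound proves the claim.

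Let $U_0$ be the set of all flags. By the Borel--Cantelli lemma, each flag lies in a last $U_j$. We call the $j$-block containing it an {\it interval of rank $j$}. The intervals partition each line. By $(*)$, each interval $I$ has an edge $e(I)$, which we choose randomly, such that all other intervals through $e(I)$ have larger rank.

Remove all the edges $e(I)$ from $T$, and join each new vertex $\ell$ to the endpoints of its intervals. We show that the resulting graph $T'$ is a tree. It lies in the contractible $2$-complex formed from $T$ by coning off the lines, with one $2$-cell for each interval. On the boundary of the cell of $I$, every removed edge other than $e(I)$ is $e(I')$ for an interval $I'$ of smaller rank. By induction on the rank, the ends of $e(I)$ are joined in $T'$. So $T'$ is connected. A cycle in $T'$ would bound a non-zero finite $2$-chain. If $I$ has maximal rank in this chain, then $e(I)$ lies in no other cell of the chain. So $e(I)$ belongs to the cycle, which is impossible.
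\end{proof}

\subsection{Reduction to tight groups}
Put $\beta(H)=\bl(H)-1/|H|$. If $H$ is the fundamental group of a finite graph of finitely generated groups with amenable edge groups, the Mayer--Vietoris sequence (see \cite{L}) gives
\begin{equation}\label{eq:mv}
\beta(H)=\sum_v\beta(H_v)+\sum_e1/|H_e| .
\end{equation}

\begin{prop}[Reduction]\label{prop:red}
Let $H$ be finitely generated, with finite subgroups of order at most $N$. Suppose that $H$ is not finite, two-ended or tight. Then $H$ is strongly treeable relative to a family $\cP$ of finitely generated subgroups with
\[
\sum_{P\in\cP}\bl(P)\le\bl(H)-\frac1{6N}.
\]
If $H$ is hyperbolic, so are the members of $\cP$.
\end{prop}

\begin{proof}
The group $H$ acts minimally on a tree $S$ with infinite slender edge stabilizers, so that the stabilizer $V$ of some vertex $v$ has infinitely many ends. If $H$ has infinitely many ends we take $S$ to be a point. The group $V$ is finitely generated, and by Stallings' theorem it splits over a finite subgroup $F$. Let $T$ be the tree of this splitting. The stabilizer of an edge of $S$ at $v$ is slender, so it fixes a vertex of $T$ or preserves the axis of one of its elements. Let $\cL$ be the set of these axes. Their stabilizers in $V$ are two-ended.

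Replace each vertex in the orbit of $v$ by a copy of $\widehat T$. Attach each edge of $S$, equivariantly, to a vertex of the copy fixed by its stabilizer. Let $\cF$ be the forest formed by all vertices of this graph and the edges of $S$. Adding to $\cF$ the random trees of Proposition \ref{prop:cone} gives a random spanning tree. Now collapse each component of $\cF$ to a point. The edges of $\widehat T$ have finite stabilizers. So $H$ is strongly treeable relative to the family $\cP$ of infinite stabilizers of components of $\cF$, one for each orbit.

Each member of $\cP$ is the fundamental group of a finite graph of finitely generated groups. If $H$ is hyperbolic, the vertex groups are hyperbolic, the edge groups are two-ended, and there is no Baumslag--Solitar subgroup. So the member is hyperbolic by \cite{BF}.

Let $\cF'$ be $\cF$ together with the edges of the copies of $T$. Its components are the vertices of a tree whose edges are the copies of the lines $\ell\in\cL$: the edge $\ell$ joins the component of the vertex $\ell$ to the component of the corresponding copy of $T$. Apply \eqref{eq:mv} to this tree, and then to each component of $\cF'$ with $\cF$ collapsed. The components of $\cF$ with finite stabilizer are the vertices of the copies of $T$ with finite stabilizer. Therefore
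\[
\bl(H)=\sum_{P\in\cP}\bl(P)+\frac1{|F|}-\sum_A\frac1{|A|},
\]
where $A$ runs over the one or two vertex groups of the splitting of $V$. Since $V$ is not two-ended, $\sum_A|F|/|A|\le\frac12+\frac13$.
\end{proof}

\begin{thm}[Treeings from slender splittings]\label{thm:tree}
A finitely generated group $G$ with a bound on the orders of its finite subgroups is strongly treeable relative to a finite family of tight subgroups. These are hyperbolic if $G$ is.
\end{thm}

\begin{proof}
Use Proposition \ref{prop:red} and Lemma \ref{lem:basic}, and induct on the integer part of $6N\bl(G)$.
\end{proof}

\section{Sparse random sets}
In this section $G$ is an infinite hyperbolic group, and random objects are defined over a Bernoulli shift $Y=K^G$.

\subsection{The location of information}
We distribute the information in an event among the coordinates. Compare the entropy inequalities of \cite{CHV}.

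\begin{lem}[Information]\label{lem:info}
One can attach to each event $E\subset Y$ a measure $J(E)$ on $G$ so that
\begin{enumerate}
\item $J(gE)=gJ(E)$ and $|J(E)|=\Pr(E)\log(1/\Pr(E))$;
\item $J(E)\le\sum J(E_i)$ for every countable partition $E=\bigsqcup E_i$;
\item for $F\subset E$, the positive measure $J(F)+J(E\setminus F)-J(E)$ has mass at most $\Pr(E)\log2$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $E$ depends on a finite set of coordinates, and order them uniformly at random. Let $f_h^-$ be the conditional probability of $E$ given the coordinates before $h$. Let $f_h^+$ be the same with the coordinate $h$ also given. Put
\[
J(E)(h)=\E\big[f_h^+\log(f_h^+/f_h^-)\big]=\E[f_h^+\log f_h^+]-\E[f_h^-\log f_h^-]\ge0 .
\]
This does not change if the finite set is enlarged. The sum over $h$ telescopes, which gives (1). The function $a\log(a/b)$ is convex and homogeneous in $(a,b)$, hence subadditive. This gives (2) for finite partitions, and (3) follows by comparing masses.

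For $F\subset E$, the positive part of $J(E)-J(F)$ has mass at most $|J(E\setminus F)|$. Together with (1), this shows that $J$ is uniformly continuous from the metric $\Pr(E\triangle F)$ to $\ell^1(G)$. So $J$ extends to all events, and (1)--(3) follow by continuity.
\end{proof}

\subsection{Limits of sparse sets}\label{ss:limit}
Let $\mathcal C$ be a compact, metrizable, totally disconnected $G$-space, and let $O\subset\mathcal C$ be closed and open. For $\omega\in\mathcal C$ put $D(\omega)=\{g:g^{-1}\omega\in O\}$, and let $\Omega=\{\omega:D(\omega)\ne\emptyset\}$. Let $\omega_n$ be random points of $\mathcal C$ such that $D(\omega_n)$ has density $\alpha_n>0$, with $\alpha_n\to0$. A compact subset of $\Omega$ is covered by finitely many translates of $O$. So, along a subsequence,
\[
\Pr(\omega_n\in E)/\alpha_n\to\mu(E)\qquad\text{for all compact open }E\subset\Omega,
\]
where $\mu$ is a $G$-invariant Radon measure on $\Omega$ with $\mu(O)=1$.

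Fr\k{a}czyk \cite{Fr} proved that sparse random subsets of exact groups are approximately hyperfinite; for trees see also \cite{CMP}. The next proposition is the consequence of this phenomenon that we need. We include a proof from Lemma \ref{lem:info}.

\begin{prop}[Two limit points]\label{prop:two}
For $\mu$-almost every $\omega$, the set $\partial D(\omega)$ has at most two points.
\end{prop}

\begin{proof}
For compact open $E\subset\Omega$ consider the measures
\[
J(\{\omega_n\in E\})\big/\big(\alpha_n\log(1/\alpha_n)\big)
\]
on the compact space $\overline G=G\cup\partial G$. Along a subsequence they converge, for every $E$, to measures $m_E$. By Lemma \ref{lem:info}, $m_E$ has mass $\mu(E)$, and is equivariant and finitely additive in $E$. So the $m_E$ define an invariant Radon measure on $\Omega\times\overline G$ which projects to $\mu$.

The action on $\overline G$ is amenable for every quasi-invariant measure \cite{A}. Hence the free action on $\Omega\times\overline G\times Y$ is amenable. Its orbit relation on the probability space $O\times\overline G\times Y$ is therefore an increasing union of finite relations \cite{CFW}. Their classes give finite sets $Q_m\ni1$ which increase to $D$. By Lemma \ref{lem:heavy} and mass transport, the probability that $1$ is $(r,K)$-heavy for the counting measure on $Q_m$ is at most $C_r/K$. If $D$ has three limit points, there is $r$ such that, for each $K$, the point $1$ is $(r,K)$-heavy for all large $m$. So this has probability zero. The translates of $O$ cover $\Omega$.
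\end{proof}

\subsection{Gaps along an axis}
Fix $w\in G$ of infinite order. A {\it gap} of $D\subset G$ of length $l$, starting at $g$, is a pair $g,gw^l\in D$ with $gw^j\notin D$ for $0<j<l$. We show that if a set of density $\alpha$ has large components, then it has few gaps that are long but much shorter than $1/\alpha$. The hypothesis on components cannot be dropped, as one sees by scattering pairs $\{g,gw^l\}$ independently.

\begin{prop}[No intermediate gaps]\label{prop:gaps}
Let $r\ge1$. Let $D_n$ be random sets of positive densities $\alpha_n\to0$, all of whose $r$-components have at least $\log(1/\alpha_n)$ points. For every $\eps>0$ there is $N$ with the following property. If $L_n=o(1/\alpha_n)$, then for large $n$ the probability that a gap of $D_n$ with length in $[N,L_n]$ starts at $1$ is less than $\eps\alpha_n$.
\end{prop}

\begin{proof}
We drop the index $n$. All constants below are independent of it.

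{\it Step 1: pieces.} Let $m=\lceil\log(1/\alpha)\rceil$. Choose a random maximal family of disjoint $r$-connected subsets of $D$ of size $m$. Each $r$-component of the remainder has fewer than $m$ points, so it is within $r$ of a chosen set. Attach it to one. This partitions $D$ into finite $r$-connected {\it pieces} of size at least $m$.

Let $E_Q$ be the event that $Q$ is a piece, and let $p_Q=\Pr(E_Q)$. When $p_Q>0$, put $\nu_Q=J(E_Q)/p_Q$. We have $\sum_{Q\ni1}p_Q=\alpha$. Choose $c$ so that the sum of $e^{-c|Q|}$ over all finite $r$-connected sets $Q\ni1$ is at most $1$. Apply the inequality $p\log(1/p)\le p\log(1/t)+t$ with $t=\alpha e^{-c|Q|}$. This gives
\begin{equation}\label{eq:pieces}
\sum_{Q\ni1}p_Q\,|\nu_Q|/|Q|\le(c+2)\alpha .
\end{equation}

{\it Step 2: the information about the end of a long gap is not located along the axis.} Let $\pi(h)$ be the least $j\in\Z$ that minimizes $d(h,w^j)$. Then $\pi(wh)=\pi(h)+1$. Put $W_R^\pm=\{h:\pm\pi(h)\ge R\}$ and $W_R=W_R^+\cup W_R^-$. As $R\to\infty$, the sets $W_R^\pm$ converge to the points $w^{\pm\infty}$.

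Call $x\in Q$ an {\it end} of $Q$ if $xw^j\notin Q$ for $0<j<N$, or if $xw^j\notin Q$ for $-N<j<0$. Call it {\it bad} if moreover $\nu_Q(xW_R)>2K$. We claim that $R$ and $K$ can be chosen so that, for all large $N$ and $n$,
\begin{equation}\label{eq:bad}
\Pr(1\text{ is a bad end of a piece})\le\eps\alpha/8 .
\end{equation}

Let $E(w)$ be the stabilizer of $\{w^{\pm\infty}\}$, and let $q=[E(w):\langle w\rangle]$. Fix a radius $s$. If $N$ is large, a ball of radius $s$ contains at most two ends of $Q$ from each left coset of $\langle w\rangle$, and so at most $2q$ from each left coset of $E(w)$. Suppose that the ball $B(y,s)$ contains more than $4q$ bad ends. Three of them, $x_1,x_2,x_3$, lie in distinct cosets of $E(w)$, so the six points $x_iw^{\pm\infty}$ are distinct. For each $i$, one of the sets $x_iW_R^\pm$ has measure greater than $K$. There are finitely many possibilities for the $y^{-1}x_i$. Hence there are $r'$ and $R$, depending only on $s$, such that $y$ is $(r',K)$-heavy for $\nu_Q$.

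If $m\ge s$, each point of $Q$ is within $s$ of at least $s/r$ points $y\in Q$. Counting pairs and using Lemma \ref{lem:heavy}, we see that $Q$ has at most
\[
\frac rs\Big(4q|Q|+|B(1,s)|\,C_{r'}|\nu_Q|/K\Big)
\]
bad ends. By mass transport and \eqref{eq:pieces}, the probability in \eqref{eq:bad} is at most
\[
\frac rs\Big(4q+|B(1,s)|\,C_{r'}(c+2)/K\Big)\alpha .
\]
Choosing first $s$ and then $K$ large proves \eqref{eq:bad}.

Let $F$ be any event on which $1$ is an end of a piece and is not bad. Partition $F$ according to this piece. By Lemma \ref{lem:info}(3), each non-empty part satisfies $J(F\cap E_Q)(W_R)\le p_Q(2K+\log2)$. So
\begin{equation}\label{eq:good}
J(F)(W_R)\le(2K+1)\alpha .
\end{equation}

{\it Step 3: entropy.} Identify $\langle w\rangle$ with $\Z$, and cut it into consecutive blocks $B_j$ of length $M=\lceil16R/\eps\rceil$. Take $N>M$ large enough for Step 2. Suppose that the gaps with length in $[N,L]$ have density at least $\eps\alpha$. Their endpoints are ends of pieces. Discard a gap if one of its endpoints is bad, or is among the first or last $R$ points of its block. On average we discard at most $\eps\alpha M/4+4R\alpha\le\eps\alpha M/2$ gaps per block.

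Let $X_j$ be $1$ if $B_j$ contains an endpoint of a remaining gap, and $0$ otherwise. This is a stationary process. At most one remaining gap starts in each block, so $p=\Pr(X_j=1)$ satisfies $\eps\alpha M/2\le p\le\alpha M$.

Partition $\{X_j=1\}$ according to the first endpoint in $B_j$ of a remaining gap, and apply \eqref{eq:good} at that point. We find that $J(\{X_j=1\})$ gives mass at most $M(2K+1)\alpha\le K'p$ to the complement of $\pi^{-1}(B_j)$, where $K'=(4K+2)/\eps$. The sum of the measures $J(A)$ over the atoms $A$ of $(X_1,\dots,X_l)$ has mass equal to the Shannon entropy $H(X_1,\dots,X_l)$. It dominates each $J(\{X_j=1\})$. Since the sets $\pi^{-1}(B_j)$ are disjoint,
\begin{equation}\label{eq:lower}
H(X_1,\dots,X_l)\ge l\,p\big(\log(1/p)-K'\big).
\end{equation}

On the other hand, each $1$ of the process has another $1$ within distance $L$. Let $Z$ be the indicator that $X_j=1$ for some $j$ with $-L\le j<0$, and let $p_z=\Pr(X_0=1,Z=z)$. Then $\Pr(Z=1)\le pL$, and $p_1\ge p/2$ by stationarity. For $pL<1$, the entropy rate is at most
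\[
H(X_0|Z)\le\sum_{z=0,1}p_z\log\frac{e\Pr(Z=z)}{p_z}
\le p\log\frac1p+2p-\frac p2\log\frac1{pL}.
\]
With \eqref{eq:lower} this gives $\log(1/pL)\le2K'+4$. But $pL\le M\alpha L\to0$.
\end{proof}

\section{Superrigidity}
In this section $G$ is one-ended, hyperbolic and not virtually a surface group, and no vertex group of its JSJ-decomposition has infinitely many ends.

The tree of Theorem \ref{thm:bow} then has only two-ended and rigid vertices. Let $v_1,\dots,v_k$ represent the orbits of rigid vertices. Their stabilizers $V_i$ are one-ended hyperbolic groups, and we fix finite symmetric generating sets $S_i$ for them. Two-ended vertices have finite valence, at least two. So there are finitely many orbits of ordered pairs of distinct rigid vertices with a common neighbor. Represent each by a pair $(v_i,tv_j)$, and choose $w\in V_i\cap tV_jt^{-1}$ of infinite order. We call the finitely many quadruples $(i,j,t,w^{\pm1})$ {\it links}.

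\subsection{Labelings and area}
Let $c_0,c_1:G\times Y\to\Lambda$ be cocycles over a Bernoulli shift. For $u:Y\to\Lambda$ define a {\it labeling} of $G$, depending on $y\in Y$, by
\[
\phi_u(g)=c_0(g^{-1},y)^{-1}\,u(g^{-1}y)\,c_1(g^{-1},y).
\]
The label of $hg$ at $hy$ is $c_0(h,y)\phi_u(g)c_1(h,y)^{-1}$. So the partition of $G$ into level sets of $\phi_u$ is a random partition. The cocycles are cohomologous if some $\phi_u$ is almost surely constant on $G$.

Labels can be copied from one point to another by any equivariant rule. Indeed, if $\tau:Y\to G$ and $u'(y)=\phi_u(\tau(y))$, then
\begin{equation}\label{eq:copy}
\phi_{u'}(g)=\phi_u\big(g\,\tau(g^{-1}y)\big).
\end{equation}

Define the {\it areas} $a_i(u)=\sum_{s\in S_i}\Pr(\phi_u(1)\ne\phi_u(s))$. They are continuous for the complete metric $d(u,u')=\Pr(u\ne u')$. Let $\cU$ be the closed ball of radius $1/4$ about the constant function $1$. Applying \eqref{eq:expand} to $\{u\ne u'\}$ we get
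\begin{equation}\label{eq:close}
d(u,u')\le C\big(a_i(u)+a_i(u')\big)\qquad(u,u'\in\cU).
\end{equation}

\subsection{Local rigidity}
\begin{prop}[Local rigidity]\label{prop:local}
Let $S$ be a finite generating set of $G$, and $Y$ a Bernoulli shift. There is $\delta>0$ such that any two cocycles with $\Pr(c_0(s,\cdot)\ne c_1(s,\cdot))\le\delta$ for all $s\in S$ are cohomologous.
\end{prop}

\begin{proof}
Suppose not, and take counterexamples with $\delta=1/n$. We mostly suppress $n$, and pass to subsequences freely. Let $\beta_i$ be the infimum of $a_i$ on $\cU$. Then $\beta_i\le a_i(1)\to0$.

{\it Step 1: some $\beta_i$ is positive.} Otherwise, by \eqref{eq:close}, minimizing sequences converge to functions $u_i$ with $a_i(u_i)=0$, and $d(u_i,1)\to0$. The labeling $\phi_{u_i}$ is constant on each coset $gV_i$, so it labels the vertices $gv_i$. For a link $(i,j,t,w)$, the event $\phi_{u_i}(1)=\phi_{u_j}(t)$ is $w$-invariant and its probability tends to $1$. By ergodicity it holds almost surely for large $n$. So all rigid vertices have the same label, and $\phi_{u_1}$ is constant. This is a contradiction.

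We may thus assume that $\beta=\beta_1=\max\beta_i>0$. Let $\eta>0$ be very small, depending on $\beta$ as specified in Step 2. Ekeland's variational principle \cite{E} gives $u_i\in\cU$ such that
\begin{equation}\label{eq:ekeland}
a_i(u_i)\le2\beta,\qquad a_i(u)\ge a_i(u_i)-\eta\,d(u,u_i)\quad\text{for all }u\in\cU .
\end{equation}
By \eqref{eq:close}, $d(u_i,1)\to0$. Write $\phi_i=\phi_{u_i}$ and
\[
D_i=\{g\in G:\phi_i(g)\ne\phi_i(gs)\text{ for some }s\in S_i\}.
\]
Let $D$ be a neighborhood of $\bigcup D_i$ of fixed radius, so large that for every link
\begin{equation}\label{eq:off}
g\notin D\ \Longrightarrow\ \phi_i(gw)=\phi_i(g)\ \text{ and }\ \phi_j(gwt)=\phi_j(gt).
\end{equation}
The density $\alpha$ of $D$ satisfies $\beta/|S_1|\le\alpha\le C'\beta$, with $C'$ independent of $n$.

{\it Step 2: the components of $D$ are large.} Here we use that the $V_i$ are one-ended, by an argument from \cite{BB,T}. Let $l\ge1$ bound the lengths of the relators in finite presentations of the $V_i$ on the $S_i$. We work in the Cayley graph of $V_i$. Suppose that $Z$ is a finite $4l$-component of $D_i\cap V_i$. Let $A$ be the $2l$-neighborhood of $Z$ together with the finite components of its complement. Then $A$ is finite and connected, and its complement is connected.

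The set $A'$ of vertices outside $A$ and adjacent to it is $l$-connected. Otherwise split it into two parts at distance greater than $l$. The edges from $A$ to the first part meet every relator loop an even number of times, hence every loop. But some loop leaves $A$ through the first part and returns through the second.

The points of $A'$ are at distance $2l+1$ from $Z$, so at distance at least $2l$ from $D_i$. Hence $\phi_i$ is constant on $A'$. Giving this label to all of $A$ strictly reduces the number of edges whose ends have different labels.

Suppose that a given set $Z$ is such a component with positive probability. Choose a small event $B$ of positive probability on which it is, disjoint from its translates by all non-trivial elements of a large ball. By \eqref{eq:copy} we can make the change on $gA$ whenever $g^{-1}y\in B$. The changes do not interfere with one another. We obtain $u\in\cU$ with $a_i(u)\le a_i(u_i)-\Pr(B)$ and $d(u,u_i)\le|A|\Pr(B)$. By \eqref{eq:ekeland}, $|A|\ge1/\eta$.

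The size of $A$ is bounded in terms of $|Z|$. We choose $\eta$ so small that $|A|\ge1/\eta$ forces $|Z|\ge\log(|S_1|/\beta)$. Then, for a fixed $r$, all $r$-components of $D$ in $G$ have at least $\log(1/\alpha)$ points.

{\it Step 3: the limit.} Let $\mathcal C$ be the compact space of equivalence relations on $G\times\{1,\dots,k\}$. Let $\omega_n$ relate $(g,i)$ and $(h,j)$ when $\phi_i(g)=\phi_j(h)$. For any $\omega\in\mathcal C$ write $\phi_i(g)$ for the class of $(g,i)$, and define $D_i$ and $D$ as above. We are in the situation of section \ref{ss:limit}, and obtain a measure $\mu$ on $\Omega$. Almost everywhere, $|\partial D|\le2$ by Proposition \ref{prop:two}, and each set $D_i\cap gV_i$ is empty or infinite by Step 2.

Write $V=V_1$. A geodesic of $V$ between points close to $\xi\in\partial V$ stays close to $\xi$. So if $\xi\notin\partial D$, then $\phi_1$ is constant on the points of $V$ near $\xi$. This defines a locally constant function $\bar\phi$ on $\partial V\setminus\partial D$.

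{\it Step 4: $\bar\phi$ is non-constant on a set of positive measure.} Suppose that it is constant almost everywhere. Let $A(\omega)$ be the set of $v\in V$ with $\phi_1(v)\ne\bar\phi$. Then $\partial A\subset\partial D$. Let $f$ be the indicator of $\{1\in A\}$, and let $\Pi$ be the averaging operator of $S_1$.

Let $\rho<1$ be the norm of $\Pi$ on the functions of mean zero on $Y$. If $h$ is locally constant with compact support in $\Omega$, then $\E h(\omega_n)=O(\alpha)$, so
\[
\E|\Pi h(\omega_n)|^2\le\rho^2\,\E|h(\omega_n)|^2+O(\alpha^2).
\]
Dividing by $\alpha$ we see that $\Pi$ has norm at most $\rho$ on $L^2(\mu)$. The function $f-\Pi f$ is bounded and supported in $\{1\in D\}$, so it is in $L^2(\mu)$. Also, $\Pi^mf(\omega)$ is the probability that the simple random walk on $V$ is in $A(\omega)$ at time $m$. The walk converges to a point of $\partial V$ with non-atomic law \cite{K}, so $\Pi^mf\to0$ pointwise. Hence $f=\sum_{m\ge0}\Pi^m(f-\Pi f)$ is in $L^2(\mu)$. That is, $\mu(1\in A)<\infty$.

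Enumerate $V$ starting with $1$, and let $\tau(\omega)$ be its first element outside $A(\omega)$. Then $\mu(\tau\ne1)<\infty$. Given $\eps>0$, choose a locally constant $\tau':\mathcal C\to V$, equal to $1$ outside a compact subset of $\Omega$, with $\mu(\tau\ne\tau')<\eps$. For $s\in S_1$ the set
\[
\big\{\omega:\phi_1(\tau'(\omega))\ne\phi_1\big(s\,\tau'(s^{-1}\omega)\big)\big\}
\]
is compact and open in $\Omega$. It has measure at most $2\eps$, since it would be null with $\tau$ in place of $\tau'$. Apply \eqref{eq:copy} to $u_1$ and $\tau'(\omega_n)$. We get $u'$ with $d(u',u_1)=O(\alpha)$ and $a_1(u')\le(2|S_1|\eps+o(1))\alpha$. For small $\eps$ and large $n$, this gives $u'\in\cU$ and $a_1(u')<\beta$, a contradiction.

{\it Step 5: the walls cross an edge group.} Consider $\omega$ for which $\bar\phi$ is not constant. As $\partial V$ is connected and has no cut point, $\partial D$ consists of two points of $\partial V$.

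We claim that for some edge $e$ at $v_1$, the two points of $\partial G_e$ lie outside $\partial D$ and have different values of $\bar\phi$. Otherwise, extend $\bar\phi$ to each $\partial_e\setminus\partial D$ by its value on $\partial G_e\setminus\partial D$, or by any constant if $\partial G_e=\partial D$. By Theorem \ref{thm:bow}(2), the extension is locally constant on $\partial G\setminus\partial D$. This contradicts Theorem \ref{thm:bow}(1). (If the tree is a point, the proof ends here.)

Since $\mu$ is invariant, there is a link $(1,j,t,w)$ such that, on a set of positive measure,
\[
\partial D\subset\partial V\setminus\{w^{\pm\infty}\}\quad\text{and}\quad\bar\phi(w^{+\infty})\ne\bar\phi(w^{-\infty}).
\]
On this set $D\cap\langle w\rangle$ is finite and non-empty. By Theorem \ref{thm:bow}(2), $\partial V\cap t\,\partial V_j=\{w^{\pm\infty}\}$, so $D_j\cap tV_j$ has no limit point. By Step 3 it is empty. Hence $\phi_j(w^mt)$ does not depend on $m$.

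Call $m\in\Z$ a {\it mismatch} if $\phi_1(w^m)\ne\phi_j(w^mt)$. Replacing $w$ by $w^{-1}$ if necessary, all large $m$ are mismatches on a set of positive measure. Translate the last point of $D\cap\langle w\rangle$ to $1$ and use \eqref{eq:off}. We find $\theta>0$ such that, for every $N$, the compact open set
\[
F_N=\{1\in D,\ \ w,\dots,w^N\notin D,\ \ m=1\text{ is a mismatch}\}
\]
has measure at least $\theta$.

{\it Step 6: conclusion.} We return to the random labelings. Since $d(u_i,1)\to0$ and the cocycles are close, the density $\delta'$ of mismatches tends to $0$. For every $N$ and all large $n$ we have $\Pr(\omega_n\in F_N)\ge\theta\alpha/2$. On this event a gap of $D$ of length greater than $N$ starts at $1$; it is finite by recurrence. By \eqref{eq:off}, all its interior points are mismatches.

By mass transport, the probability that such a gap starts at $1$ and has length greater than $L$ is at most $\delta'/(L-1)$. Take $L=1+4\delta'/(\theta\alpha)$, which is $o(1/\alpha)$. Then a gap with length in $[N,L]$ starts at $1$ with probability at least $\theta\alpha/4$. As $N$ is arbitrary, this contradicts Proposition \ref{prop:gaps}, which applies by Step 2.
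\end{proof}

\subsection{From local to global rigidity}
The last step follows Popa's scheme of malleability and weak mixing \cite{P1}.

\begin{thm}[Superrigidity]\label{thm:rigid}
Every Bernoulli shift of $G$ is superrigid.
\end{thm}

\begin{proof}
Let $c:G\times K^G\to\Lambda$ be a cocycle. Let $Y=(K\times K\times[0,1])^G$, with points $y=(x,x',U)$. Let $x^t\in K^G$ agree with $x'$ where $U<t$, and with $x$ elsewhere. Put $c_t(g,y)=c(g,x^t)$. Approximating $c(s,\cdot)$ by a function of finitely many coordinates, we see that $\Pr(c_t(s,\cdot)\ne c_{t'}(s,\cdot))$ tends to $0$ uniformly with $|t-t'|$. By Proposition \ref{prop:local}, $c_0$ and $c_1$ are cohomologous. Writing $z=(x',U)$, we get $u$ with
\[
u(gx,gz)=c(g,x)\,u(x,z)\,c(g,x')^{-1}.
\]
Let $\tilde x$ be an independent copy of $x$, and put $F(x,\tilde x,z)=u(x,z)u(\tilde x,z)^{-1}$. Then $F(gx,g\tilde x,gz)=c(g,x)F(x,\tilde x,z)c(g,\tilde x)^{-1}$. For an independent copy $\tilde z$ of $z$, the event $F(x,\tilde x,z)=F(x,\tilde x,\tilde z)$ is invariant. It has positive probability because $\Lambda$ is countable. By ergodicity, $F$ does not depend on $z$.

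So $F=f(x)f(\tilde x)^{-1}$, where $f=u(\cdot,z)$ for a typical $z$. It follows that $f(gx)^{-1}c(g,x)f(x)$ takes the same value at $x$ and at $\tilde x$. This cocycle is therefore a homomorphism.
\end{proof}

\section{The canonical family}
\begin{thm}[Decomposition]\label{thm:main}
Every hyperbolic group $G$ has a finite almost malnormal family $\cR(G)$ of subgroups, unique up to conjugacy, such that
\begin{enumerate}
\item each member is hyperbolic, tight and not virtually a surface group;
\item $G$ is strongly treeable relative to $\cR(G)$;
\item the Bernoulli shifts of each member are superrigid;
\item every finitely generated one-ended subgroup of $G$ whose Bernoulli shifts are superrigid is conjugate into a member.
\end{enumerate}
The group $G$ is strongly treeable if and only if $\cR(G)$ is empty.
\end{thm}

\begin{proof}
Take the family of Theorem \ref{thm:tree} and delete the virtually surface groups. By Lemma \ref{lem:basic}, what remains is almost malnormal and satisfies (1) and (2). Theorem \ref{thm:rigid} gives (3). Lemma \ref{lem:fix}, applied to $[0,1]^G$, gives (4). So the conjugates of the members are exactly the maximal subgroups of the kind described in (4), which proves uniqueness.

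If $\cR(G)$ is empty, $G$ is strongly treeable by (2). If it is not, then by (3) and Lemma \ref{lem:fix} no Bernoulli shift of $G$ is treeable.
\end{proof}

\begin{thm}[Characterization of superrigidity]\label{thm:char}
For a one-ended hyperbolic group $G$ the following are equivalent.
\begin{enumerate}
\item Every Bernoulli shift of $G$ is superrigid.
\item Some free action of $G$ is superrigid.
\item $G$ is tight and not virtually a surface group.
\item $G$ is not virtually a surface group, and no vertex group of its JSJ-decomposition has infinitely many ends.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (1) implies (2), and (3) implies (4). If (2) holds, Theorem \ref{thm:main}(2) and Lemma \ref{lem:fix} give $G\in\cR(G)$, hence (3). Theorem \ref{thm:rigid} says that (4) implies (1).
\end{proof}

By the equivalence of (3) and (4), in the one-ended case of Proposition \ref{prop:red} we may always use the JSJ-decomposition, once virtually surface groups are set aside. So $\cR(G)$ is found by alternating JSJ-decompositions with splittings over finite groups.

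Finally we show that $\cR(G)$ is an invariant of the Bernoulli shift. The argument is modeled on the uniqueness of free factors in \cite{AG}. We use two known results. Free ergodic actions of non-elementary hyperbolic groups with isomorphic crossed product von Neumann algebras are orbit equivalent \cite{PV}. If a free, weakly mixing, superrigid action of a torsion-free group $R$ is stably orbit equivalent to a free ergodic action of $R'$, then the latter is induced from a finite index subgroup isomorphic to $R$ \cite[section 5]{P1}.

\begin{cor}[Invariance]\label{cor:oe}
Let $G,G'$ be torsion-free non-elementary hyperbolic groups. Suppose that a Bernoulli shift of $G$ and one of $G'$ have isomorphic crossed product von Neumann algebras. Then there is a bijection $\cR(G)\to\cR(G')$ which pairs isomorphic groups.
\end{cor}

\begin{proof}
We may assume that the two actions have the same orbits on $X$, with $gx=\omega(g,x)x$ and $\omega(g,x)\in G'$. Let $\Delta=\bigsqcup G/R$ over $R\in\cR(G)$, and define $\Delta'$ similarly. Apply Lemma \ref{lem:fix} to each $R$ and extend equivariantly. We get maps $\theta_x:\Delta\to\Delta'$ with $\theta_{gx}(gv)=\omega(g,x)\theta_x(v)$. In the same way we get $\theta'_x:\Delta'\to\Delta$.

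The law of $\theta'_x\theta_x(v)$ is invariant under the stabilizer of $v$, whose only finite orbit in $\Delta$ is $\{v\}$. So, by symmetry, $\theta_x$ and $\theta'_x$ are inverse bijections. By ergodicity of $R$, they match $G/R$ with an orbit $G'/R'$ which does not depend on $x$. On a set of positive measure where $\theta_x(R)=g'R'$, the map $x\mapsto g'^{-1}x$ is a stable orbit equivalence between the actions of $R$ and $R'$. The action of $R'$ is mixing, so it is not induced from a proper subgroup. Hence $R\cong R'$.
\end{proof}

\section{Final remarks}
A non-elementary hyperbolic group with $\bl=0$ is tight by Proposition \ref{prop:red}, and is not virtually a surface group. So its Bernoulli shifts are superrigid, as the conjecture recalled in the introduction predicts. The example below shows that the converse fails for countable targets. For the circle as target the converse is a theorem of Peterson--Sinclair \cite{PS}.

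We have not obtained a classification for all finitely presented groups. Theorem \ref{thm:tree} does not need hyperbolicity, but both propositions of section 4 use it. It is natural to ask whether a non-amenable, torsion-free, finitely presented tight group has superrigid Bernoulli shifts. The slender JSJ-decomposition of \cite{FP} should then play the role of Theorem \ref{thm:bow}.

\begin{example}
Let $G$ be a hyperbolic fundamental group of a finite graph of free groups with cyclic edge groups. A finitely generated one-ended subgroup inherits such a decomposition. Its vertex groups cannot all be cyclic, so it is not tight. Hence $G$ is strongly treeable, even if its JSJ-decomposition has no surface piece.

Now let $\Sigma$ be a closed orientable hyperbolic surface, let $w\in\pi_1\Sigma$ be non-trivial and not a proper power, and let $G=\pi_1\Sigma*_{\langle w\rangle}\pi_1\Sigma$. This is a one-ended hyperbolic limit group with $\bl(G)=-2\chi(\Sigma)>0$, and it is not virtually a surface group. If $w$ does not fill $\Sigma$, cutting along a curve disjoint from $w$ shows that $G$ is a graph of free groups as above. So $G$ is strongly treeable.

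Suppose that $w$ fills $\Sigma$. If $w$ were hyperbolic in some cyclic splitting of $G$, the amalgam would be obtained by cutting an enclosing surface along a simple closed curve \cite[Propositions 2.2 and 4.7, Remark 4.9]{FP}. Then $\pi_1\Sigma$ would be free, or would split over a cyclic group with $w$ elliptic. Neither is possible. So $w$, and with it both factors, are elliptic in all cyclic splittings of $G$.

If $G$ were not tight, each factor, being one-ended, would fix a vertex of the forest $\cF$ of Proposition \ref{prop:red}. The factors share $w$, so by almost malnormality $G$ would be a member of $\cP$. This contradicts the inequality in that proposition. Hence $G$ is tight, and its Bernoulli shifts are superrigid.

Thus an amalgam of two strongly treeable groups over a maximal cyclic subgroup can have superrigid Bernoulli shifts. In particular, the strong treeability of elementarily free groups \cite{CGMT} does not extend to limit groups.
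\end{example}

\end{document}
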